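\documentclass[12pt, a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\def\Aut{\operatorname{Aut}}
\def\gr{\operatorname{gr}}
\def\tor{\operatorname{tor}}
\def\F{\mathbb{F}}
\def\K{\mathbb{K}}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\OO{\mathcal{O}}
\def\LL{\mathcal{L}}
\def\NN{\mathcal{N}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Finite-index self-embeddings of periodic groups and scale invariance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finitely generated periodic group is never isomorphic to a proper subgroup of finite index. This settles the conjectures of Benjamini and of Nekrashevych and Pete on scale-invariant groups for all periodic groups. More generally, we show that the elements of finite order cannot be dense in a finitely generated profinite group which is isomorphic to a proper open subgroup. We also prove the Nekrashevych--Pete conjecture for groups of subexponential growth that are built from abelian and periodic groups. The main tool is a joint spectral radius for non-linear actions on vector spaces over $\F_p((t))$.
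\end{abstract}

\maketitle

\section{Introduction}\label{sec: intro}

\noindent Groups which contain a copy of themselves as a proper subgroup of finite index arise from self-coverings of manifolds, from self-similar actions on rooted trees, and from renormalisation on Cayley graphs. The basic example is $\Z^d$, and Gromov's work on expanding maps \cite{Gro} suggests that such groups should be close to nilpotent. Benjamini called a finitely generated infinite group $G$ \emph{scale-invariant} if it has a descending chain of finite-index subgroups, all isomorphic to $G$, with finite intersection. He conjectured that such a group is virtually nilpotent. Nekrashevych and Pete \cite{NP} found counterexamples, among them the lamplighter groups, the soluble Baumslag--Solitar groups and $\Z^d\rtimes GL_d(\Z)$. They then posed the same problem for \emph{strongly scale-invariant} groups, for which the chain has the form $(\varphi^n(G))_n$ for a single injective endomorphism $\varphi$. See \cite[Question 1.1]{NP} and \cite[Conjecture 1.14]{vL}.

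The conclusion of these conjectures has been obtained under several additional hypotheses. Van Limbeek \cite{vL} proved it when the subgroups in the chain are normal. The Nekrashevych--Pete conjecture was proved for virtually polycyclic groups by Der\'e \cite{Der}, see also \cite{War}, and for virtually soluble groups of finite abelian ranks by Der\'e and Pengitore \cite{DP}. Hurder, Lukina and van Limbeek \cite{HLvL} approached it through Cantor dynamics. On the profinite side, Reid \cite{Rei} showed that a finitely generated profinite group which is isomorphic to a proper open subgroup has an infinite abelian normal subgroup.

The counterexamples in \cite{NP} are built from self-similar actions, which are also a major source of infinite finitely generated periodic groups \cite{Gri1,GS}. Here \emph{periodic} means that every element has finite order. It is therefore natural to look for scale-invariant groups among the periodic ones. Reid's theorem excludes those whose profinite completion is just infinite. It does not exclude, for instance, the permutational wreath products of a finite abelian group with the Grigorchuk group, which resemble the lamplighter groups. To our knowledge, neither conjecture had been decided for periodic groups.

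The first aim of this paper is to settle both conjectures for this class, with no assumption on the intersection of the chain. The second is to apply the same method to groups of subexponential growth. We prove the following:
\begin{itemize}[leftmargin=1cm]
\item[(1)] A finitely generated periodic group is not isomorphic to a proper subgroup of finite index. In fact, in any finitely generated group with such a subgroup, some coset of a finite-index subgroup consists of elements of infinite order (Theorem~\ref{thm: discrete}).

\item[(2)] A finitely generated profinite group which is isomorphic to a proper open subgroup has a non-empty open subset with no element of finite order (Theorem~\ref{thm: profinite}).

\item[(3)] Suppose that every non-trivial quotient of $G$ has a non-trivial normal subgroup which is abelian or periodic. If $G$ is strongly scale-invariant, then it is virtually nilpotent or it contains a free subsemigroup of rank two (Theorem~\ref{thm: growth}).
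\end{itemize}
We do not know whether the hypothesis on quotients in (3) can be removed. In particular, we do not decide whether a group of intermediate growth can be scale-invariant.

Our starting point is the decomposition of Reid \cite{Rei} together with the structure theory of contraction groups due to Gl\"ockner and Willis \cite{GW1}. These reduce the problem to a $p$-adic case, which is classical, and to a group $D$ of additive automorphisms of $\F_p((t))^d$ which is normalised by multiplication by $t$. If $D$ commuted with $t$, then Schur's theorem on periodic linear groups would apply. But $D$ can be far from linear, and it can contain infinite finitely generated periodic groups, see Example~\ref{ex: Nottingham}. Actions on $\F_p((t))^d$ that are compatible with $t$ were also studied in \cite{GW2}, where the acting group is itself contracted and a fixed vector is found. Our $D$ is not contracted, and we look for an element that is far from unipotent.

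To find it, we show that the operators $g-1$, for $g$ in a suitable open subgroup of $D$, have positive joint spectral radius and admit an extremal norm. The joint spectral radius is due to Rota and Strang \cite{RS}. Extremal norms for irreducible sets of matrices go back to Barabanov \cite{Bar} and Elsner \cite{Els}, see also \cite{Wir}, and \cite{Bre} for valued fields. We adapt these ideas to operators that are not linear. For the extremal norm, the leading terms of our operators become linear over a subfield of finite index in $\F_p(t)$, so Jacobson's form of Engel's theorem applies to them. The passage from group commutators to brackets of leading terms is the familiar one from Lie methods for the Burnside problem.

The paper is organised as follows. In Section~\ref{sec: modules} we introduce contraction modules, and in Section~\ref{sec: radius} we find elements of infinite order in the irreducible ones. In Section~\ref{sec: profinite} we attach contraction modules to self-embeddings of profinite groups. We prove (1) and (2) in Section~\ref{sec: periodic} and (3) in Section~\ref{sec: growth}. Section~\ref{sec: examples} contains examples.

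\section{Contraction modules}\label{sec: modules}

\noindent Homomorphisms of profinite groups are assumed to be continuous, and for profinite groups finite generation is meant topologically. We use repeatedly that a finitely generated profinite group has only finitely many open subgroups of each index, and that these subgroups are again finitely generated.

Fix a prime $p$, and put $\K=\F_p((t))$ and $\OO=\F_p[[t]]$. A finite-dimensional $\K$-vector space $V$ carries its usual locally compact topology. A \emph{lattice} in $V$ is a finitely generated $\OO$-submodule that spans $V$.

\begin{definition}\label{def: module}
A \emph{contraction module} is a triple $(V,\Lambda,D)$ consisting of a non-zero finite-dimensional $\K$-vector space $V$, a lattice $\Lambda\subset V$, and a finitely generated profinite group $D$ acting continuously and faithfully on $V$ by automorphisms of the additive group, such that
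\begin{enumerate}
\item[(M1)] $g\Lambda=\Lambda$ for all $g\in D$; and
\item[(M2)] $tDt^{-1}=D$, and $\alpha(g)=tgt^{-1}$ defines a continuous automorphism $\alpha$ of $D$.
\end{enumerate}
It is \emph{irreducible} if $0$ and $V$ are the only $D$-invariant $\K$-subspaces of $V$.
\end{definition}

\noindent We stress that the elements of $D$ are not required to be $\K$-linear.

\begin{notation}\label{not: norm}
Put $|0|=0$ and $|v|=p^{-n}$ for $v\in t^n\Lambda\setminus t^{n+1}\Lambda$. By (M1) and (M2), $D$ preserves $t^n\Lambda$ for every $n\in\Z$, so it acts by isometries. For $j\geq1$ we let
\[
D_j=\{g\in D\mid |gv-v|\leq p^{-j}|v|\text{ for all }v\in V\}.
\]
\end{notation}

\begin{lemma}\label{lem: congruence}
Let $(V,\Lambda,D)$ be a contraction module.
\begin{enumerate}[(a)]
\item Each $D_j$ is an open normal subgroup of $D$, and $\alpha(D_j)=D_j$.
\item If $g\in D$ fixes $\Lambda$ pointwise, then $g=1$.
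\end{enumerate}
\end{lemma}
\begin{proof}
The kernel $D'$ of the action of $D$ on the finite group $\Lambda/t^j\Lambda$ is open and normal. We have $g\in D_j$ if and only if $(g-1)t^n\Lambda\subset t^{n+j}\Lambda$ for all $n\in\Z$. Hence $D_j=\bigcap_{n\in\Z}\alpha^n(D')$. The subgroups $\alpha^n(D')$ all have the same index, so there are only finitely many of them. This gives (a).

For (b), let $v\in V$ and $j\geq1$. Since $\alpha$ has finite order on $D/D_j$, we can choose $n$ such that $t^nv\in\Lambda$ and $t^{-n}gt^n=gh$ with $h\in D_j$. Then $ghv=v$, so $|gv-v|=|v-hv|\leq p^{-j}|v|$. As $j$ is arbitrary, $gv=v$.
\end{proof}

\noindent The next lemma is the only place where irreducibility is used.

\begin{lemma}\label{lem: uniform}
Let $(V,\Lambda,D)$ be an irreducible contraction module. There is an integer $c\geq0$ such that, for every $v\in V$, the $\OO$-span $\Lambda_v$ of $Dv$ contains every $w\in V$ with $|w|\leq p^{-c}|v|$.
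\end{lemma}
\begin{proof}
By (M2) we have $\Lambda_{t^nv}=t^n\Lambda_v$, so it suffices to consider $v$ in the compact set $\Lambda\setminus t\Lambda$.

Let $W$ be the $\K$-span of $Dv$. It is closed, and the vectors $t^nhv$ with $n\in\Z$ and $h\in D$ generate a dense subgroup of $W$. Each $g\in D$ permutes these vectors, because $gt^nhv=t^n\alpha^{-n}(g)hv$. Thus $W$ is $D$-invariant, and so $W=V$. It follows that $\Lambda_v\supset t^b\Lambda$ for some $b\geq0$.

If $v'\in v+t^{b+1}\Lambda$, then $gv'-gv\in t^{b+1}\Lambda$ for all $g\in D$. Hence
\[
t^b\Lambda\subset\Lambda_v\subset\Lambda_{v'}+t^{b+1}\Lambda,
\]
and Nakayama's lemma gives $t^b\Lambda\subset\Lambda_{v'}$. So the same $b$ works on a neighbourhood of $v$, and compactness completes the proof.
\end{proof}

\section{A joint spectral radius and elements of infinite order}\label{sec: radius}

\noindent In this section we prove the technical result on which the paper rests.

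\begin{thm}\label{thm: module}
Let $(V,\Lambda,D)$ be an irreducible contraction module, and let $E$ be an infinite closed normal subgroup of $D$. Then there are $y\in E$, $j\geq1$ and an open set $\Omega\subset V$ with $0$ in its closure such that
\begin{equation}\label{eq: transcendental}
f(g)v\neq0\quad\text{for all }g\in yD_j,\ v\in\Omega\text{ and }f\in\F_p[X]\setminus\{0\}.
\end{equation}
In particular, every element of $yD_j$ has infinite order.
\end{thm}

\noindent For the rest of the section we fix $(V,\Lambda,D)$ and $E$ as in the theorem, and $c$ as in Lemma~\ref{lem: uniform}.

\begin{notation}\label{not: Sigma}
We put
\[
Y=\bigcup_{n\in\Z}\alpha^n(E\cap D_1)\quad\text{and}\quad\Sigma=\{y-1\mid y\in Y\},
\]
and we write $\Sigma^n$ for the set of products of $n$ elements of $\Sigma$, with $\Sigma^0=\{1\}$. For $n\geq0$ and $v\in V$ we let
\[
\nu_n(v)=\sup_{S\in\Sigma^n}|Sv|\quad\text{and}\quad a_n=\sup_{v\in\Lambda}\nu_n(v).
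\]
\end{notation}

\noindent The set $Y$ is a union of normal subgroups of $D$. So it is invariant under conjugation by $D$, and it contains the commutator of any two of its elements. It is also invariant under $\alpha^{\pm1}$ and contained in $D_1$. Since $E$ is infinite and $D_1$ is open, $Y\neq\{1\}$.

\begin{lemma}\label{lem: radius}
There is $\rho\in(0,1)$ such that $\rho^n\leq a_n\leq p^c\rho^n$ for all $n\geq0$.
\end{lemma}
\begin{proof}
We have $\nu_n(v+w)\leq\max\{\nu_n(v),\nu_n(w)\}$ and $\nu_n(v)\leq p^{-n}|v|$. Since $\Sigma^n$ is invariant under conjugation by $D$ and by $t^{\pm1}$, we also have
\begin{equation}\label{eq: invariance}
\nu_n(gv)=\nu_n(v)\quad\text{and}\quad\nu_n(tv)=p^{-1}\nu_n(v)\quad\text{for }g\in D,\ v\in V.
\end{equation}
Writing $f\in\OO$ as a polynomial plus a multiple of $t^m$, we get
\[
\nu_n(fv)\leq\max\{\nu_n(v),p^{-m}|v|\}\quad\text{for every }m\geq0.
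\]
Hence $\nu_n(fv)\leq\nu_n(v)$, and therefore $\nu_n(w)\leq\nu_n(v)$ for all $w\in\Lambda_v$. By \eqref{eq: invariance}, the supremum of $\nu_n$ over $t^m\Lambda$ is $p^{-m}a_n$. So Lemma~\ref{lem: uniform} yields
\[
p^{-c}a_n|v|\leq\nu_n(v)\leq a_n|v|\quad\text{for all }v\in V.
\]
Now $\nu_{m+n}(v)=\sup_{S\in\Sigma^n}\nu_m(Sv)$, and we deduce that
\[
p^{-c}a_ma_n\leq a_{m+n}\leq a_ma_n .
\]
As $Y\neq\{1\}$ and the action is faithful, $0<a_1\leq p^{-1}$. Thus all $a_n$ are positive, the sequence $(a_n)$ is submultiplicative, and $(p^{-c}a_n)$ is supermultiplicative. By Fekete's lemma, $\rho=\lim_na_n^{1/n}$ exists and
\[
\rho=\inf_{n\geq1}a_n^{1/n}=\sup_{n\geq1}(p^{-c}a_n)^{1/n}.
\]
This gives the stated bounds, and $p^{-c}a_1\leq\rho\leq p^{-1}$.
\end{proof}

\noindent We now define the extremal norm
\[
\|v\|=\sup_{n\geq0}\rho^{-n}\nu_n(v).
\]
It satisfies the ultrametric inequality. By Lemma~\ref{lem: radius}, \eqref{eq: invariance} and the inequality $\nu_n(sv)\leq\nu_{n+1}(v)$ for $s\in\Sigma$, we have
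\begin{equation}\label{eq: extremal}
|v|\leq\|v\|\leq p^c|v|,\qquad\|gv\|=\|v\|,\qquad\|tv\|=p^{-1}\|v\|,\qquad\|sv\|\leq\rho\|v\|
\end{equation}
for all $v\in V$, $g\in D$ and $s\in\Sigma$. The norm is locally constant on $V\setminus\{0\}$, so it takes finitely many values on $\Lambda\setminus t\Lambda$. Its non-zero values therefore lie in finitely many cosets of $p^{\Z}$.

For $r>0$ let $V_{\leq r}$ and $V_{<r}$ be the closed and the open ball of radius $r$ for this norm. Both are compact open subgroups of $V$. We put
\[
\gr V=\bigoplus_{r>0}V_{\leq r}/V_{<r}.
\]
Each summand is finite, only finitely many summands with $r\in(p^{-1},1]$ are non-zero, and $t$ maps the summand of degree $r$ bijectively onto that of degree $r/p$. So $\gr V$ is a free $\F_p[t,t^{-1}]$-module of finite rank with a homogeneous basis.

\begin{definition}\label{def: symbol}
An additive map $T:V\to V$ is \emph{$\lambda$-bounded}, for $\lambda>0$, if $\|Tv\|\leq\lambda\|v\|$ for all $v\in V$. Its \emph{symbol} $\sigma_\lambda(T)$ is the additive endomorphism of $\gr V$ given by the induced maps $V_{\leq r}/V_{<r}\to V_{\leq\lambda r}/V_{<\lambda r}$.
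\end{definition}

\noindent The symbol is additive in $T$, and it satisfies
\[
\sigma_{\lambda\mu}(TT')=\sigma_\lambda(T)\sigma_\mu(T')\quad\text{and}\quad\sigma_\lambda(tTt^{-1})=t\sigma_\lambda(T)t^{-1}
\]
whenever $T$ is $\lambda$-bounded and $T'$ is $\mu$-bounded. It vanishes precisely when $\|Tv\|<\lambda\|v\|$ for all $v\neq0$.

\begin{lemma}\label{lem: symbols}
Let $\LL_1=\{\sigma_\rho(s)\mid s\in\Sigma\}$, and let $\LL$ be the smallest set of endomorphisms of $\gr V$ that contains $\LL_1$ and is closed under $(w,w')\mapsto ww'-w'w$.
\begin{enumerate}[(a)]
\item If $y\in D$ is such that $y-1$ is $\lambda$-bounded, and if $p^{c-j}<\lambda$, then $g-1$ is $\lambda$-bounded and $\sigma_\lambda(g-1)=\sigma_\lambda(y-1)$ for all $g\in yD_j$.
\item There is $m\geq1$ such that every element of $\LL$ commutes with $t^m$.
\item Every element of $\LL$ has the form $\sigma_\lambda(y-1)$, where $\lambda<1$, $y\in Y$, and $y-1$ is $\lambda$-bounded.
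\end{enumerate}
\end{lemma}
\begin{proof}
For $h\in D_j$ the map $y(h-1)$ is $p^{c-j}$-bounded by \eqref{eq: extremal}. Since $yh-1=(y-1)+y(h-1)$, we obtain (a).

By (a) and Lemma~\ref{lem: congruence}(a), the set $\LL_1$ is finite. Conjugation by $t$ permutes it, so some $t^m$ commutes with all of its elements. This gives (b).

The elements of $\LL_1$ have the form stated in (c). Suppose that $y,z\in Y$, and that $y-1$ and $z-1$ are $\lambda$-bounded and $\mu$-bounded, where $\lambda,\mu<1$. Then $\sigma_1(y)$ and $\sigma_1(z)$ are the identity, and hence so is $\sigma_1(y^{-1}z^{-1})$. The identity
\[
y^{-1}z^{-1}yz-1=y^{-1}z^{-1}\bigl((y-1)(z-1)-(z-1)(y-1)\bigr)
\]
shows that the left-hand side is $\lambda\mu$-bounded, and that its symbol is the bracket of $\sigma_\lambda(y-1)$ and $\sigma_\mu(z-1)$. As $y^{-1}z^{-1}yz\in Y$, (c) follows by induction.
\end{proof}

\noindent We use the following case of Jacobson's theorem on weakly closed sets \cite[Chapter II, \S2, Theorem 1]{Jac}. Let $\LL$ be a set of nilpotent linear operators on a finite-dimensional vector space over any field, and suppose that $ww'-w'w\in\LL$ for all $w,w'\in\LL$. Then there is $n$ such that every product of $n$ elements of $\LL$ is zero.

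\begin{proof}[Proof of Theorem~\ref{thm: module}]
We first claim that some element of $\LL$ is not nilpotent. Suppose otherwise, and take $m$ as in Lemma~\ref{lem: symbols}(b). The module $\gr V$ is free of finite rank over $\F_p[t^m,t^{-m}]$, so we may regard $\LL$ as a set of matrices over the field $\F_p(t^m)$. By Jacobson's theorem there is $n\geq1$ such that every product of $n$ elements of $\LL_1$ vanishes. This means that
\[
\|Sv\|<\rho^n\|v\|\quad\text{for all }S\in\Sigma^n\text{ and }v\neq0.
\]
The non-zero ratios $\|Sv\|/\|v\|$ lie in finitely many cosets of $p^{\Z}$. So there is $\theta<1$ such that every $S\in\Sigma^n$ is $\theta\rho^n$-bounded. Lemma~\ref{lem: radius} and \eqref{eq: extremal} now give
\[
\rho^{nl}\leq a_{nl}\leq p^c\theta^l\rho^{nl}\quad\text{for all }l\geq1,
\]
which is impossible. This proves the claim.

By Lemma~\ref{lem: symbols}(c), there are $\lambda<1$ and $y\in Y$ such that $w=\sigma_\lambda(y-1)$ is not nilpotent and commutes with $t^m$. After conjugating by a power of $t$, we may assume that $y\in E$. Since $\gr V$ has a finite homogeneous basis over $\F_p[t^m,t^{-m}]$, there is $v_0\in V\setminus\{0\}$ whose class $\bar v_0\in V_{\leq\|v_0\|}/V_{<\|v_0\|}$ satisfies $w^n\bar v_0\neq0$ for all $n\geq0$. Choose $j\geq1$ with $p^{c-j}<\lambda$, and put
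\[
\Omega=\bigcup_{l\in\Z}t^{ml}\bigl(v_0+V_{<\|v_0\|}\bigr).
\]
This set is open and has $0$ in its closure.

Let $g\in yD_j$ and $v\in\Omega$. The class of $v$ in $\gr V$ is $t^{ml}\bar v_0$ for some $l$, and $\sigma_\lambda(g-1)=w$ by Lemma~\ref{lem: symbols}(a). As $w^nt^{ml}\bar v_0=t^{ml}w^n\bar v_0\neq0$, we have
\[
\|(g-1)^nv\|=\lambda^n\|v\|\quad\text{for all }n\geq0.
\]
These norms are non-zero and pairwise distinct, so the vectors $(g-1)^nv$ are linearly independent over $\F_p$. The polynomials $(X-1)^n$ form a basis of $\F_p[X]$, and \eqref{eq: transcendental} follows. Taking $f=X^n-1$ shows that $g$ has infinite order.
\end{proof}

\section{Self-embeddings of profinite groups}\label{sec: profinite}

\noindent In this section $U$ is a finitely generated profinite group, and $\varphi:U\to U$ is an injective endomorphism with open image. We show that $\varphi$ is either $p$-adic in nature or gives rise to a contraction module. This reduction follows the lines of \cite{Rei}, see also \cite{vL,HLvL}. The first lemma is due to Reid, and we include a short proof.

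\begin{lemma}\label{lem: Reid}
There is a decomposition $U=N_0\rtimes D_U$ into closed subgroups such that
\[
D_U=\bigcap_{n\geq0}\varphi^n(U),\qquad\varphi(D_U)=D_U,\qquad\varphi(N_0)\subset N_0,
\]
and the groups $\varphi^n(N_0)$ form a basis of neighbourhoods of $1$ in $N_0$. Moreover, $[N_0:\varphi(N_0)]=[U:\varphi(U)]$.
\end{lemma}
\begin{proof}
Let $I_m$ be the intersection of the open subgroups of $U$ of index at most $m$. The $I_m$ are open and normal, they form a basis of neighbourhoods of $1$, and $\varphi(I_m)\subset I_m$. On the finite group $U/I_m$, the maps induced by $\varphi^{n!}$ are eventually equal to a single idempotent. Hence $\varphi^{n!}$ converges uniformly to an idempotent endomorphism $e$ of $U$ that commutes with $\varphi$.

Put $N_0=\ker e$ and $D_U=e(U)$. Then $U=N_0\rtimes D_U$, and $\varphi$ maps both factors into themselves. For each $m$ we have $\varphi^n(N_0)\subset I_m$ for all large $n$, while some positive power of $\varphi$ induces the identity on $D_UI_m/I_m$. So $\varphi(D_U)$ is dense in $D_U$, and hence equal to it. Thus $\varphi^n(U)=\varphi^n(N_0)\rtimes D_U$, which gives the remaining assertions.
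\end{proof}

\begin{notation}\label{not: N}
Let $N$ be the direct limit of $N_0\xrightarrow{\varphi}N_0\xrightarrow{\varphi}\cdots$, topologised so that the first copy of $N_0$ is open. The map $\varphi$ extends to an automorphism of $N$, and we put $N_n=\varphi^n(N_0)$ for $n\in\Z$. The conjugation action of $D_U$ on $N_0$ extends to a continuous action on $N$ by
\[
d\cdot\varphi^{-n}(x)=\varphi^{-n}\bigl(\varphi^n(d)\,x\,\varphi^n(d)^{-1}\bigr)\quad\text{for }x\in N_0,\ n\geq0.
\]
This action preserves every $N_n$, and $\varphi(d\cdot x)=\varphi(d)\cdot\varphi(x)$ for all $x\in N$.
\end{notation}

\noindent The pair $(N,\varphi)$ is a \emph{contraction group}. That is, $N$ is totally disconnected and locally compact, and $\varphi$ is an automorphism with $\varphi^n(x)\to1$ for all $x\in N$. We need the following consequences of Theorems A and B and of the existence of composition series in \cite{GW1}.

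\begin{thm}[Gl\"ockner--Willis]\label{thm: GW}
Let $(N,\varphi)$ be a contraction group, and let $\tor(N)$ be its set of elements of finite order.
\begin{enumerate}[(a)]
\item $\tor(N)$ is a closed subgroup, and $N=\tor(N)\times N^{(p_1)}\times\cdots\times N^{(p_r)}$ for distinct primes $p_i$ and $\varphi$-stable torsion-free $p_i$-adic Lie groups $N^{(p_i)}$. The factors are invariant under all automorphisms of the topological group $N$.
\item If $\tor(N)\neq1$, then there are a finite simple group $F$ and a continuous open surjective homomorphism $\pi:N\to\bigoplus_{j<0}F\times\prod_{j\geq0}F$ whose coordinates satisfy $\pi_j\circ\varphi=\pi_{j-1}$.
\end{enumerate}
\end{thm}

\noindent We also use some standard facts from \cite{DDMS}. A compact $p$-adic Lie group $C$ has a torsion-free open subgroup, it embeds in some $GL_n(\Z_p)$, and $\Aut(C)$ is again a compact $p$-adic Lie group.

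\begin{prop}\label{prop: dichotomy}
One of the following holds.
\begin{enumerate}[(a)]
\item There are surjective homomorphisms from $U$ onto finitely many groups $L_1,\dots,L_r$, where $L_i$ is a compact $p_i$-adic Lie group, such that the intersection of their kernels is contained in $D_U$. If $\varphi(U)\neq U$, then some $L_i$ is infinite.
\item There are a prime $p$, an irreducible contraction module $(V,\Lambda,D)$ over $\F_p((t))$ with $D$ infinite, and a surjective homomorphism $U\to\Lambda\rtimes D$ that intertwines $\varphi$ with $(v,g)\mapsto(tv,tgt^{-1})$.
\end{enumerate}
\end{prop}
\begin{proof}
Suppose first that $\tor(N)=1$. Let $C_i$ be the projection of $N_0$ to $N^{(p_i)}$. It is a $D_U$-invariant compact $p_i$-adic Lie group. Let $L_i$ be the image of the resulting homomorphism $U=N_0\rtimes D_U\to C_i\rtimes\Aut(C_i)$. If $xd$, with $x\in N_0$ and $d\in D_U$, lies in all the kernels, then every projection of $x$ is trivial, so $x=1$. If $\varphi(U)\neq U$, then $N_0\neq1$. So some $C_i$ is non-trivial and torsion-free, and then $L_i\supset C_i$ is infinite. Thus (a) holds.

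Now suppose that $\tor(N)\neq1$, and take $F$ and $\pi$ as in Theorem~\ref{thm: GW}(b). We claim that $F$ is abelian, so assume that it is not. Define the \emph{level} of an open subgroup $M$ of $N_0$ to be the least $n\geq0$ with $N_n\subset M$. Let $X_n$ be the set of open normal subgroups $M$ of $N_0$ of level $n$ with $N_0/M\cong F$. Each $X_n$ is invariant under $D_U$.

Since $\pi(N_0)$ is compact and open, $\pi_j(N_0)=F$ for all large $j$, and there is a least $j_0$ with $\pi_{j_0}(N_0)\neq1$. As $\pi_j(N_n)=\pi_{j-n}(N_0)$, the group $N_0\cap\ker\pi_j$ lies in $X_{j-j_0+1}$ for all large $j$. So $X_n\neq\emptyset$ for all large $n$. On the other hand, $F$ is non-abelian and simple, so the intersection of any $l$ distinct normal subgroups with quotient $F$ has index $|F|^l$. Hence
\[
|F|^{|X_1|+\cdots+|X_n|}\leq[N_0:N_n]=[N_0:N_1]^n .
\]
It follows that there is $b$ such that $1\leq|X_n|\leq b$ for infinitely many $n$. For each such $n$, the group $M_n=\bigcap_{M\in X_n}M$ is $D_U$-invariant and has level $n$. So the groups $M_n\rtimes D_U$ are infinitely many distinct open subgroups of $U$ of index at most $|F|^b$. This contradicts finite generation and proves the claim.

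Thus $F$ is cyclic of some prime order $p$. Let $V'$ be the quotient of $N$ by the closed subgroup generated by all commutators and $p$-th powers. It is non-zero because it maps onto $\pi(N)$. Both $\varphi$ and $D_U$ act on $V'$, and we write $t$ for the automorphism induced by $\varphi$. Let $\Lambda'$ be the image of $N_0$. The compact groups $t^n\Lambda'$, for $n\in\Z$, form a basis of neighbourhoods of $0$ and exhaust $V'$. So $\Lambda'$ is a complete torsion-free $\OO$-module with $\Lambda'/t\Lambda'$ finite, and hence it is free of finite rank. Therefore $V'$ is a finite-dimensional $\K$-vector space with its usual topology, and $\Lambda'$ is a lattice.

Let $V$ be the quotient of $V'$ by a maximal proper $D_U$-invariant $\K$-subspace. Let $\Lambda$ be the image of $\Lambda'$ in $V$, and let $D$ be the quotient of $D_U$ by the kernel of its action on $V$. Then $D$ is a quotient of $U$, so it is finitely generated. If $d\in D_U$ acts as $g$, then $\varphi(d)$ acts as $tgt^{-1}$. Hence $(V,\Lambda,D)$ is an irreducible contraction module, and the natural surjection $U\to\Lambda\rtimes D$ has the property stated in (b). If $D$ were finite, then $\Lambda$ would be open in the finitely generated group $\Lambda\rtimes D$, and so it would be finitely generated. This is impossible for an infinite elementary abelian group. Thus (b) holds.
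\end{proof}

\section{Periodic groups}\label{sec: periodic}

\noindent We can now prove our main results.

\begin{thm}\label{thm: profinite}
Let $U$ be a finitely generated profinite group which is isomorphic to a proper open subgroup of itself. Then $U$ has a non-empty open subset consisting of elements of infinite order.
\end{thm}
\begin{proof}
It suffices to find such a subset in a quotient of $U$. We apply Proposition~\ref{prop: dichotomy}. In case (a), some $L_i$ is infinite. It has a torsion-free open subgroup $L'$, and $L'\setminus\{1\}$ is non-empty and open. In case (b), the coset $yD_j$ given by Theorem~\ref{thm: module} for $E=D$ is open in $D$.
\end{proof}

\noindent To pass to a discrete group $G$ we use its profinite completion $\widehat G$. We do not assume that $G$ is residually finite. Recall that if $H$ has finite index in $G$, then the natural map $\widehat H\to\widehat G$ is injective. Its image is open of index $[G:H]$, and the preimage of this image in $G$ is $H$. So an injective endomorphism $\varphi$ of $G$ with image of finite index induces an injective endomorphism $\widehat\varphi$ of $\widehat G$ with open image of the same index. The preimage of $\widehat\varphi^{\,n}(\widehat G)$ in $G$ is $\varphi^n(G)$.

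\begin{thm}\label{thm: discrete}
Let $G$ be a finitely generated group which is isomorphic to a proper subgroup of finite index. Then some coset of a finite-index normal subgroup of $G$ consists of elements of infinite order. In particular, a finitely generated periodic group is not isomorphic to a proper subgroup of finite index, and no periodic group is scale-invariant.
\end{thm}
\begin{proof}
By Theorem~\ref{thm: profinite}, some coset of an open normal subgroup of $\widehat G$ consists of elements of infinite order. The image of $G$ is dense, so the preimage of this coset in $G$ is a coset of a finite-index normal subgroup. Its elements have infinite order because their images do. For the last assertion, a scale-invariant group is infinite and the intersection of its chain is finite, so some term of the chain is a proper subgroup.
\end{proof}

\noindent We record three consequences. For the second, let $G$ be a group of automorphisms of the rooted tree $X^*$ of words over a finite alphabet with $|X|\geq2$. If $g$ fixes $x\in X$, its \emph{section} $g|_x$ is defined by $g(xw)=xg|_x(w)$. Recall that $G$ is \emph{self-replicating} if it is transitive on $X$ and, for each $x\in X$, the map $g\mapsto g|_x$ takes the stabiliser of $x$ onto $G$.

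\begin{cor}\label{cor: consequences}
Let $G$ be a finitely generated periodic group.
\begin{enumerate}[(a)]
\item If $H$ is a proper subgroup of finite index in $G$, then $\widehat H\not\cong\widehat G$.
\item If $G\leq\Aut(X^*)$ is self-replicating, then some non-trivial element of $G$ fixes a subtree $xX^*$ pointwise. In particular, the action on the boundary of $X^*$ is not topologically free.
\item If $G$ is the fundamental group of a connected CW-complex $Z$, then no connected cover of $Z$ of finite degree greater than one is homotopy equivalent to $Z$.
\end{enumerate}
\end{cor}
\begin{proof}
The elements of finite order are dense in $\widehat G$, so (a) follows from Theorem~\ref{thm: profinite}. In (b), the stabiliser of $x$ has index $|X|$. By Theorem~\ref{thm: discrete} the surjection $g\mapsto g|_x$ is not injective, and the elements of its kernel fix $xX^*$ pointwise. Part (c) is Theorem~\ref{thm: discrete} applied to the fundamental group of the cover.
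\end{proof}

\begin{remark}\label{rem: manifolds}
Infinite finitely presented periodic groups have recently been constructed \cite{OAI}. So Corollary~\ref{cor: consequences}(c) applies to some closed manifolds with infinite fundamental group.
\end{remark}

\section{Strong scale invariance and growth}\label{sec: growth}

\noindent We now use the full strength of Theorem~\ref{thm: module} to treat groups that may have elements of infinite order. By a \emph{free subsemigroup} we mean one of rank two. A group of subexponential growth has no free subsemigroup, and a group with no free subsemigroup has no quotient with one.

\begin{definition}\label{def: hyper}
A group is \emph{hyper-(abelian or periodic)} if each of its non-trivial quotients has a non-trivial normal subgroup that is abelian or periodic.
\end{definition}

\noindent This class contains every group with a finite normal series whose factors are soluble or periodic. For example, it contains the permutational wreath products of $\Z$ with the first Grigorchuk group whose intermediate growth was established by Bartholdi and Erschler \cite{BE}.

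\begin{thm}\label{thm: growth}
Let $G$ be a finitely generated hyper-(abelian or periodic) group with no free subsemigroup, and let $\varphi$ be an injective endomorphism of $G$ with image of finite index. Then $\bigcap_n\varphi^n(G)$ contains a normal subgroup $R$ of $G$ such that $G/R$ is virtually nilpotent. In particular, if $G$ is strongly scale-invariant, then it is virtually nilpotent.
\end{thm}

\noindent The proof relies on the following proposition. We call the image of $x\in\Lambda\rtimes D$ in $D$ the \emph{linear part} of $x$.

\begin{prop}\label{prop: lamplighter}
Let $(V,\Lambda,D)$ be an irreducible contraction module with $D$ infinite. Let $\Gamma$ be a dense subgroup of $\Lambda\rtimes D$ which is mapped into itself by $(v,g)\mapsto(tv,tgt^{-1})$. If $\Gamma$ has a non-trivial normal subgroup $M$ that is abelian or periodic, then $\Gamma$ contains a free subsemigroup.
\end{prop}
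\begin{proof}
Put $T=\Gamma\cap\Lambda$. We first show that $T\neq0$.

The closure $\overline M$ is normal in $\Lambda\rtimes D$, so its image $E$ is a closed normal subgroup of $D$. If $x\in\overline M$ has linear part $e$, then taking commutators of $x$ with elements of $\Lambda$ gives
\begin{equation}\label{eq: commutator}
(e-1)\Lambda\subset\overline M\cap\Lambda .
\end{equation}
If $M$ is abelian, then $x$ centralises $(e-1)\Lambda$, and so $(e-1)^2\Lambda=0$. In that case $e^p-1=(e-1)^p$ vanishes on $\Lambda$, and $e^p=1$ by Lemma~\ref{lem: congruence}(b). So whether $M$ is abelian or periodic, the elements of finite order are dense in $E$. By Theorem~\ref{thm: module}, $E$ is finite.

Suppose that $T=0$. Then $M$ embeds in $E$, so $M$ is finite and $\overline M\cap\Lambda=M\cap\Lambda=0$. By \eqref{eq: commutator} and Lemma~\ref{lem: congruence}(b) we get $E=1$, and hence $M=1$. This is a contradiction, so $T\neq0$.

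The subgroup $T$ is normal in $\Gamma$, and $tT\subset T$. So its closure is a non-zero $D$-invariant $\OO$-submodule of $\Lambda$, which is open by Lemma~\ref{lem: uniform}. Take $y$, $j$ and $\Omega$ from Theorem~\ref{thm: module}, applied to $D$ itself. Since $\Omega$ is open and has $0$ in its closure, there is $v\in T\cap\Omega$. Since $\Gamma$ is dense, there is $x\in\Gamma$ whose linear part $g$ lies in $yD_j$. For $\varepsilon_0,\dots,\varepsilon_{n-1}\in\{0,1\}$ we have, in $\Lambda\rtimes D$,
\[
(v^{\varepsilon_0}x)(v^{\varepsilon_1}x)\cdots(v^{\varepsilon_{n-1}}x)=\Bigl(\sum_{i=0}^{n-1}\varepsilon_ig^iv\Bigr)\cdot x^n .
\]
The linear part $g^n$ of this element determines $n$, and then \eqref{eq: transcendental} shows that the element determines all the $\varepsilon_i$. Thus $x$ and $vx$ generate a free subsemigroup.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: growth}]
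We apply Proposition~\ref{prop: dichotomy} to $U=\widehat G$ and $\widehat\varphi$. In case (b), the image $\Gamma$ of $G$ in $\Lambda\rtimes D$ is a non-trivial quotient of $G$, and it satisfies the hypotheses of Proposition~\ref{prop: lamplighter}. So it contains a free subsemigroup, which is impossible. Hence we are in case (a).

The image of $G$ in each $L_i$ is a finitely generated linear group in characteristic zero with no free subsemigroup. It is virtually soluble by the Tits alternative \cite{Tit}. By a theorem of Rosenblatt \cite{Ros}, a finitely generated soluble group with no free subsemigroup is virtually nilpotent. Let $R$ be the kernel of $G\to L_1\times\cdots\times L_r$. Then $G/R$ is virtually nilpotent. The image of $R$ in $\widehat G$ lies in $D_U=\bigcap_n\widehat\varphi^{\,n}(\widehat G)$, so $R\subset\bigcap_n\varphi^n(G)$.

If this intersection is finite, then so is $R$. The centraliser of $R$ then has finite index in $G$, and it is a central extension of a virtually nilpotent group. So $G$ is virtually nilpotent.
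\end{proof}

\begin{remark}\label{rem: what is left}
The proof shows what a strongly scale-invariant group of intermediate growth would have to look like. It would have a quotient $\Gamma$ as in Proposition~\ref{prop: lamplighter} with no non-trivial abelian or periodic normal subgroup. In particular, $\Gamma$ would be dense in $\Lambda\rtimes D$ and yet meet $\Lambda$ trivially. We have not been able to exclude this.
\end{remark}

\section{Examples}\label{sec: examples}

\noindent We first check that the hypotheses and the conclusion of Theorem~\ref{thm: discrete} are the right ones.

\begin{example}\label{ex: hypotheses}
Finite generation cannot be dropped, since $\bigoplus_{\N}\Z/p\Z$ is isomorphic to a subgroup of index $p$. Nor can finite index be dropped. The first Grigorchuk group is finitely generated and periodic, and it has an injective endomorphism that is not surjective \cite{Gri2}.
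\end{example}

\begin{example}\label{ex: lamplighter}
Let $G=\F_p[u,u^{-1}]\rtimes\langle u\rangle$ be the lamplighter group. Multiplying the first coordinate by $t=u-1$ defines an injective endomorphism with image of index $p$. The corresponding contraction module has $V=\K$, $\Lambda=\OO$ and $D=\{(1+t)^a\mid a\in\Z_p\}$. Every subgroup of finite index in $G$ has elements of order $p$. So Theorem~\ref{thm: discrete} cannot be strengthened to say that $G$ is virtually torsion-free.
\end{example}

\noindent In Example~\ref{ex: lamplighter} the group $D$ is $\K$-linear. Our last example shows why the linear theory is not enough.

\begin{example}\label{ex: Nottingham}
Let $p$ be odd, and let $\NN$ be the Nottingham group of continuous field automorphisms $\tau$ of $\K$ with $\tau(t)\in t+t^2\OO$. It is a finitely generated pro-$p$ group, and it contains a copy of every finitely generated pro-$p$ group \cite{Cam1,Cam2}. Let $D=(1+t\OO)\rtimes\NN$ act on $\K$, with the first factor acting by multiplication. Since
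\[
t\tau t^{-1}=\frac{t}{\tau(t)}\,\tau\quad\text{for }\tau\in\NN,
\]
we have $tDt^{-1}=D$. As $t/\tau(t)$ runs through $1+t\OO$, the group $D$ is generated by $\NN$ and $t\NN t^{-1}$, so it is finitely generated. Thus $(\K,\OO,D)$ is an irreducible contraction module.

The orbit of $1\in\OO$ under $D$ generates $\OO$ additively. Hence $U=\OO\rtimes D$ is a finitely generated pro-$p$ group, and it is isomorphic to its subgroup $t\OO\rtimes D$ of index $p$. The group $D$ contains the Gupta--Sidki $p$-group \cite{GS}, which is infinite, finitely generated and periodic. By Schur's theorem, $D$ is therefore not linear over any field. So $U$ has infinite finitely generated periodic subgroups, and Theorem~\ref{thm: profinite} shows that none of them is dense.
\end{example}

\end{document}
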